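\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theointro}{Theorem}
\newtheorem{corointro}[theointro]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\F}{\mathbb F}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}\newcommand{\MM}{\mathcal M}\newcommand{\SC}{\mathcal S}
\newcommand{\KK}{\mathcal K}\newcommand{\FF}{\mathcal F}
\newcommand{\Of}{\mathcal O_{C^\flat}}\newcommand{\ag}{\mathfrak a}
\newcommand{\as}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Pic}{Pic}
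\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}

\title{Artin--Schreier equations and $p$-torsion line bundles\\ on the first Drinfeld covering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Sigma$ be a geometric connected component of the first covering of Drinfeld's symmetric space of dimension $d\ge2$ over $\Q_p$. We determine all the \'etale $\Z/p$-torsors on $\Sigma$ and give their equations. Modulo those coming from the base, they are parametrized by the measures on $\Q_p^{d+1}/(1+p\Z_p)$, with values in $\Of$, on which multiplication by $p$ acts as a power of Frobenius. This computes the $p$-torsion of $\Pic(\Sigma)$. We deduce that, for a supersingular representation $\pi$ of $\GL_{d+1}(\Q_p)$, Scholze's mod $p$ Jacquet--Langlands functor reduces in degree one to the group cohomology $H^1(\SL_{d+1}(\Q_p),\pi)$.
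\end{abstract}

\tableofcontents

\section*{Introduction}

Let $p$ be a prime, $n=d+1$, and let $\HH$ be Drinfeld's symmetric space of dimension $d$ for $\Q_p$, over a completed algebraic closure $C$. The cohomology with $p$-torsion coefficients of the tower of coverings of $\HH$ is expected to carry a mod $p$ local Langlands correspondence. It is known for $\HH$ itself \cite{CDN1}, and for $d=1$ it is studied in \cite{CDN2} by means of the correspondence for $\GL_2(\Q_p)$. Much less is known about the coverings when $d\ge2$.

Let $\Sigma$ be a connected component over $C$ of the first covering $\Sigma^1$. Junger \cite{J} found a global equation for $\Sigma$ and computed its invertible functions. By the Kummer sequence, what remains to be found in $H^1(\Sigma,\F_p)$ is the $p$-torsion of $\Pic(\Sigma)$. Taylor \cite{T} showed that this group is not zero, although $\Pic(\HH)=0$: the second covering provides a subgroup of order $p^n$. (See \cite{GJ} for the higher cohomology of $\mathbb G_m$ on $\HH$.) We determine the whole group, for every $p$ and every $d\ge2$.

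We need some notation. Put $E=\Q_p^n$ and $G=\SL_n(\Q_p)$, so that $\HH$ is a space of lines in $E\otimes C$. For a lattice $\Lambda\subset E$ put $V_\Lambda=\Lambda/p\Lambda$, and let $\vol\Lambda\in p^\Z$ be its volume, with $\vol\Z_p^n=1$. Over the vertex $\Lambda$ of the building, a point of $\Sigma^1$ is a vector $z^\Lambda\in E\otimes C$ such that
\begin{equation}\label{eq:sigma}
\prod_{\lambda\in V_\Lambda^\vee\setminus0}\lambda(z^\Lambda)=p^{-1},
\end{equation}
the forms $\lambda$ being lifted to $\Lambda^\vee$. For $v\in V_\Lambda\setminus0$ let $h_v$ be the product of the $\lambda\in V_\Lambda^\vee$ with $\lambda(v)=1$. Let $\SC$ be the space of locally constant, compactly supported functions $E\to\F_p$ that are invariant under $1+p\Z_p$. A \emph{measure} is a linear map on $\SC$. We put
\[
\MM=\{\text{measures }\mu:\SC\to\Of\ \text{ such that }\ \mu(pA)=\mu(A)^{p^n}\text{ whenever }\mathbf 1_A\in\SC\}.
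\]

\begin{theointro}\label{thA}
Assume $d\ge2$. For $\mu\in\MM$ there is a unique class $c(\mu)\in H^1(\Sigma,\F_p)$ given over each vertex $\Lambda$ by the equation
\[
y^p-y=\sum_{v\in V_\Lambda\setminus0}\Big(\big(\mu(v+p\Lambda)-\mu(p\Lambda)\big)^{\vol\Lambda}\Big)^\sharp\ \sum_{b=1}^{p-1}h_v(z^\Lambda)^b .
\]
The map $\mu\mapsto c(\mu)$ induces $G$-equivariant isomorphisms
\[
H^1(\Sigma,\F_p)\cong H^1(\HH,\F_p)\oplus\MM,\qquad \Pic(\Sigma)[p]\cong\MM .
\]
\end{theointro}

\begin{rem}\leavevmode
\begin{itemize}
\item Restriction maps $\MM$ onto the group of all $\Of$-valued measures on $\Z_p^n\setminus p\Z_p^n$, so $\Pic(\Sigma)[p]$ is uncountable. The kernel $\F_{p^n}\delta_0$ is the group of $\SL_n(\Z_p)$-invariants, hence is Taylor's subgroup.
\item By \cite[Th.~4.5]{J}, $H^1(\HH,\F_p)=\OO^*(\HH)/p$ is the dual of $\St_1$, the space of locally constant $\F_p$-valued functions on the set of rational hyperplanes, modulo constants.
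\end{itemize}
\end{rem}

The tower above $\Sigma$ has a pro-$p$ Galois group, so Theorem \ref{thA} has consequences for all levels at once. Let $D$ be the division algebra of invariant $1/n$ over $\Q_p$ and $J=\SL_1(D)\cap(1+\Pi_D\OO_D)$. The quotient $T=\SL_1(D)/J$ is the Galois group of $\Sigma/\HH$. Scholze \cite{S} attaches to a smooth mod $p$ representation $\pi$ of $\GL_n(\Q_p)$ a sheaf $\FF_\pi$ on $\PP^d_C$, whose cohomology is his candidate for the mod $p$ Jacquet--Langlands correspondence. As an $\SL_1(D)$-equivariant sheaf, $\FF_\pi$ is defined for any smooth representation of $G$. Let $\SC_0\subset\SC$ be the space of functions vanishing at $0$.

\begin{theointro}\label{thB}
Assume $d\ge2$. Let $\pi$ be a smooth $\F_p$-representation of $G$ with $\pi^G=0$.
\begin{enumerate}
\item If $\Hom_G(\SC_0\oplus\St_1,\pi)=0$, then $H^1(\PP^d_C,\FF_\pi)=H^1(G,\pi)$, with trivial action of $\SL_1(D)$.
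\item If $\pi$ is admissible, the quotient of $H^1(\PP^d_C,\FF_\pi)^J$ by its $T$-invariants has dimension $n\dim\Hom_G(\SC,\pi)$.
\end{enumerate}
\end{theointro}

\begin{corointro}\label{corC}
Let $n\ge3$ and let $\pi$ be an irreducible admissible $\overline\F_p$-representation of $\GL_n(\Q_p)$. Suppose that $\pi$ is not a character, not a twist of $\St_1$, and not a quotient of a representation induced from a character of the stabilizer of a line of $E$. Then $H^1(\PP^{n-1}_C,\FF_\pi)=H^1(G,\pi)$, with trivial action of $\SL_1(D)$. This applies to every supersingular $\pi$.
\end{corointro}

\begin{rem}\leavevmode
\begin{itemize}
\item For a supersingular representation of $\GL_3(\Q_p)$, this determines Scholze's functor in all degrees below the middle one. The vanishing theorems of \cite{L,JL,HM,Y} for induced representations concern the degrees above the middle.
\item We treat only the base field $\Q_p$ and degree one. We do not give a formula for the Picard groups of the higher coverings.
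\end{itemize}
\end{rem}

The proof studies the ramification of a torsor along the special fibre, through the filtration of Bloch and Kato \cite{BK} and Kato's refined Swan conductor \cite{K}. A torsor more ramified than those of Theorem \ref{thA} would produce a twisted closed $1$-form on the special fibre of Deligne's model of $\HH$. Section \ref{sec:forms} shows that there is no such form. The reason is a variant of the classical fact that the projective plane over $\F_p$, with its incidences, does not lift modulo $p^2$. The resulting bound (Section \ref{sec:cond}) leaves one possible pole for each line of $V_\Lambda$. The coefficients of these poles are the values of the measure (Sections \ref{sec:exist} and \ref{sec:end}).

\subsection*{Conventions}

From now on $n=d+1\ge3$. We put $N=p^n-1$, $[r]=(p^r-1)/(p-1)$, $k=\overline\F_p$ and $\breve K=W(k)[1/p]$. We fix $\varpi,\theta\in C$ with $\varpi^{p-1}=-p$ and $\theta^N=p$. We identify $\OO_C/p$ with $\Of/p^\flat$ and omit the symbol $\sharp$. The letter $L$ denotes a finite extension of $\breve K(\varpi,\theta)$, which we enlarge freely. A torsor on one of our affinoids descends to some $L$, and functions will have coefficients in some $L$. An element is \emph{small} if its norm is $<1$. We write $f\approx g$ if $|f/g-1|<1$ at every point. Cohomology of spaces is \'etale, and cohomology of groups is continuous.

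\section{The first covering}

\subsection{Equations in terms of lattices}

A \emph{frame} is an ordered basis $e$ of $E$. Let $\Lambda$ be the lattice it spans and $z_1,\dots,z_n$ its coordinates. For $1\le r\le n$ the \emph{rotated frame} $(pe_{r+1},\dots,pe_n,e_1,\dots,e_r)$ spans a lattice $\Lambda_r$, and the $\Lambda_r$ are the vertices of a chamber $\sigma$. Put $x_r=z_{r+1}/z_r$ for $r\le d$, and $x_n=pz_1/z_n$. Deligne's model of the tube of $\sigma$ is a formal affine neighbourhood of the origin in $x_1\cdots x_n=p$, and $\Lambda_r$ corresponds to the component $x_r=0$ \cite[\S1]{J}. We write $\Sigma_\tau$ for the affinoid of $\Sigma$ above a closed simplex $\tau$.

For $p\Lambda\subset\Lambda'\subset\Lambda$ put $t_{\Lambda,\Lambda'}(z)=z\prod_\lambda\lambda(z)$, where $\lambda$ runs through representatives of the nonzero elements of $\Lambda'^\vee/\Lambda^\vee$.

\begin{prop}\label{prop:eq}
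Over the open star of $\Lambda$, the covering $\Sigma^1$ is given by \eqref{eq:sigma}. The vectors $z^\Lambda$ are defined up to $\approx$, form a $G$-equivariant family, and satisfy $z^\Lambda\approx t_{\Lambda,\Lambda'}(z^{\Lambda'})$. For a suitable identification of the Galois group with $\mu_N$, an element $\zeta$ multiplies $z^\Lambda$ by $\zeta^{\vol\Lambda}$.
\end{prop}

\begin{proof}
Over the open star of $\Lambda'$, a form outside $\Lambda'^\vee$ has larger absolute value than every form in $\Lambda'^\vee$. So the choices of representatives do not matter, and $t_{\Lambda,\Lambda'}\circ t_{\Lambda',\Lambda''}\approx t_{\Lambda,\Lambda''}$ for $p\Lambda\subset\Lambda''\subset\Lambda'\subset\Lambda$. Moreover $t_{p\Lambda,p\Lambda'}(pz)=p\,t_{\Lambda,\Lambda'}(z)$, and \eqref{eq:sigma} reads $t_{p^{-1}\Lambda,\Lambda}(z^\Lambda)=z^\Lambda/p$. It follows that the maps $t_{\Lambda,\Lambda'}$ preserve the equations \eqref{eq:sigma} and glue them to a $\mu_N$-torsor over $\breve K$. This torsor is $\GL_n(\Z_p)$-invariant and agrees with $\Sigma^1$ over the standard vertex, by the result of Teitelbaum and Wang recalled in \cite[Th.~2.7]{J}. An invariant $\mu_N$-torsor is determined by this restriction \cite[Lemme~4.8]{J}. The two actions of $G$ agree because $G$ is perfect.
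\end{proof}

Thus $T=\mu_{[n]}$. The affinoid $\Sigma_\Lambda$ has good reduction, with coordinates $\theta z^\Lambda$. Its reduction $Y_\Lambda\subset V_\Lambda\otimes k$ is the Deligne--Lusztig variety $\Delta=\text{const}\neq0$, where $\Delta$ is the product of one form from each line of $V_\Lambda^\vee$. In these coordinates $\OO^+(\Sigma_\Lambda)/p=\OO(Y_\Lambda)\otimes_k\OO_C/p$.

For an affine subspace $A\subset V_\Lambda\setminus0$, let $h_A$ be the product of the forms equal to $1$ on $A$. Its degree is $p^{d-\dim A}$. The first identity below is an instance of Goss's formula for power sums over a finite vector space.

\begin{lem}\label{lem:h}\leavevmode
\begin{enumerate}
\item For $1\le b\le p-1$ we have $h_A^{bp^{\dim A}}=\sum_{v\in A}h_v^b$ in characteristic $p$.
\item Let $p\Lambda\subsetneq\Lambda'\subsetneq\Lambda$, let $U=\Lambda'/p\Lambda$, and let $W$ be a complement of $U$ in $V_\Lambda$. If $A'\subset V_{\Lambda'}$ maps bijectively onto $A\subset U\setminus0$, then $h_{A+W}(z^\Lambda)\approx h_{A'}(z^{\Lambda'})$.
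\end{enumerate}
\end{lem}

\begin{proof}
1. It suffices to show $h_A^{bp}=\sum_ah_{A_a}^b$ when $A=v+W$ is cut into hyperplanes $A_a=v+aw+W'$, $a\in\F_p$. Let $\lambda_1,\lambda_2$ vanish on $W'$ and be dual to $v,w$. Put $y_i=\prod_\lambda(\lambda_i+\lambda)$, where $\lambda$ runs through the forms vanishing on $A$. This product is additive in $\lambda_i$, so $h_A=y_1$ and $h_{A_a}=y_1^p-y_1(y_2-ay_1)^{p-1}$. With $y=y_2/y_1$ the claim becomes $\sum_a(y-a)^{-b}=(y-y^p)^{-b}$. This is clear for $b=1$ and follows for $b<p$ by differentiation.

2. Restrict the forms equal to $1$ on $A'$ to $p\Lambda/p\Lambda'$. Each form on this space is obtained $\deg h_{A+W}$ times. Those restricting to $0$ contribute $h_{A+W}(z^{\Lambda'})$. The others contribute the factor defining $t_{\Lambda,\Lambda'}$, raised to the power $\deg h_{A+W}$.
\end{proof}

\subsection{Chambers}

Fix a frame. Put $A_j=e_j+\langle e_{j+1},\dots,e_n\rangle\subset V_\Lambda$ and $H_j=h_{A_j}$. The dominant monomial of $H_j$ for $z_1\gg\dots\gg z_n$ is
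\[
g_j=\pm z_j\prod_{l<j}z_l^{(p-1)p^{j-1-l}},\qquad\text{so that}\qquad g_{j+1}=\pm x_jg_j^p .
\]
The dominant monomial of $\Delta$ is $g_1\cdots g_n$, up to a constant. Evaluate the $g_j$ at $z^\Lambda$, which we rescale over the open chamber by a unit $\approx1$ so that $g_1\cdots g_n$ is constant. Then the part of $\Sigma$ above the open chamber is an open polyannulus with monomials $g^a$, $a\in\Z^n/\Z(1,\dots,1)$. By Lemma \ref{lem:h}, rotating the frame permutes the $g_j$ cyclically, up to $\approx$.

Let $B_\sigma$ be the ring of bounded functions on this polyannulus over $L$, and $R_\sigma$ its unit ball. Each vertex $s$ of $\sigma$ defines a Gauss norm $|\cdot|_s$ on $B_\sigma$. We extend it to $1$-forms using the basis $(\dlog x_r)_{r\le d}$. We have $|g_j|_\Lambda=|\theta|^{-p^{j-1}}$, and $|g^a|_{\Lambda_r}=|g^a|_\Lambda\,|p|^{\ord_r(g^a)}$, where
\begin{equation}\label{eq:ord}
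[n]\ord_r(g_j)=\begin{cases}-p^{j-1}[n-r]&\text{if }j\le r,\\ p^{j-r-1}[r]&\text{if }j>r.\end{cases}
\end{equation}
On $Y_\Lambda$, $\ord_r$ is the valuation extending the order of vanishing along $\PP(U)$, where $U=\langle e_1,\dots,e_r\rangle$. We also write it $\ord_U$.

The following units play the role of the inverses of the Raynaud coordinates of \cite[\S6]{J}.

\begin{lem}\label{lem:gamma}
There are units $\gamma_1,\dots,\gamma_n$ on $\Sigma_\sigma$ with the following property. On $\Sigma_{\Lambda_r}$, the unit $\gamma_j$ equals the function $H_{j-r}(z^{\Lambda_r})$ of the rotated frame (indices modulo $n$), up to a factor in $1+p\OO^+$.
\end{lem}

\begin{proof}
Since $\Sigma^1$ is a Kummer covering \cite[Th.~4.9]{J}, it has a unit $\gamma$ over $\breve K$ with the same character as $H_j(z^\Lambda)$. The quotients $q_r=H_{j-r}(z^{\Lambda_r})/\gamma$ descend to the base. After multiplying $\gamma$ by a monomial in the $x_r$, each $q_r$ has norm $1$ at $\Lambda_r$. By Lemma \ref{lem:h}, $q_r\approx q_{r'}$ over the open edge joining $\Lambda_r$ to $\Lambda_{r'}$. So the reductions of the $q_r$ are units on the components of the special fibre, and they agree on the intersections. Glue them, lift the result, and multiply $\gamma$ by it.
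\end{proof}

\begin{lem}\label{lem:glue}
The map $H^1(\Sigma,\F_p)\to\prod_sH^1(\Sigma_s,\F_p)$, where $s$ runs through the vertices, is injective. Its image consists of the families that extend to every closed chamber. The same holds with coefficients in any $\F_p$-vector space.
\end{lem}

\begin{proof}
Normalize Deligne's model over $\OO_L$ in $\Sigma_\sigma$. The covering extracts a root, of order prime to $p$, of a monomial times a unit. So the normalization is log smooth, and its closed strata are normal. It has a single point above the origin, with completed local ring $R_\sigma$. Since $T$ permutes transitively the components above a stratum, every intersection of components of the special fibre is irreducible. The same follows for the faces $\tau$ of $\sigma$.

A torsor on $\Sigma_\tau$ that is trivial at the vertices is unramified in codimension one on this model. By logarithmic purity \cite[Th.~7.6]{I} it is Kummer \'etale, hence \'etale because its group is a $p$-group. It is trivial on each component, hence trivial by the connectedness of the intersections. Finally, the $\Sigma_\tau$ are connected and the building is contractible. The \v Cech spectral sequence therefore identifies $H^1(\Sigma,\F_p)$ with the compatible families of classes on the closed chambers.
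\end{proof}

\subsection{Weighted norms}

For $1\le b\le p-1$ and $i\in\Z/n$, let $\chi_{b,i}(\zeta)=\zeta^{bp^i}$. These characters of $T$ are nontrivial and pairwise distinct. Indeed, as $n\ge3$, any two indices can be shifted simultaneously into $[0,n-2]$, where $bp^i<[n]$. We say that $\chi_{b,i}$ has \emph{type} $j\in[1,n]$ at $\Lambda$ if it is the character of $g_j^b$, that is, if $p^{j-1}\vol\Lambda\equiv p^i\bmod N$. For a function or a form $f$ with this character we put
\[
\|f\|_\Lambda=|f|_\Lambda/|g_j^b|_\Lambda .
\]
For fixed $b$, we extend this to sums over $i$ by taking the maximum. For an eigenfunction we have $\|f^p\|_\Lambda\ge\|f\|_\Lambda^p$, with equality if $j<n$.

\section{Closed forms on the special fibre}\label{sec:forms}

\subsection{Forms on the Deligne--Lusztig variety}

Let $Y=Y_\Lambda$ and $V=V_\Lambda$, and let $\omega$ be a $1$-form on $Y$ that is an eigenvector for $T$. Choose an integer $\kappa$ in the class modulo $[n]$ given by its character. Then $\omega$ is the restriction of a unique form $\eta$ on the complement of the rational hyperplanes in $V\otimes k$ that is homogeneous of degree $\kappa$ and killed by the Euler field. If $p\mid\kappa$, then $\omega$ is closed if and only if $\eta$ is.

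For each basis $e$ of $V$, expanding in $z_1\gg\dots\gg z_n$ gives $\eta=\sum g^a\eta_a$ with $\eta_a\in\bigoplus_l k\dlog z_l$. Changing $\kappa$ multiplies this series by a power of $g_1\cdots g_n$ and a unit of $k[[x_1,\dots,x_d]]$. We say that $\omega$
\begin{itemize}
\item is \emph{logarithmic} if, for every basis, all its monomials satisfy $\ord_r\ge0$ for all $r$;
\item has \emph{weight} $(b,j)$ if, for every basis, all its monomials are of the form $g_j^bx_1^{n_1}\cdots x_d^{n_d}$ with $n_r\ge0$.
\end{itemize}
If $\omega$ is closed of weight $(b,j)$, its term in $g_j^b$ is $m(e)\,d(g_j^b)$ for some $m(e)\in k$. We call $m(e)$ the \emph{leading coefficient}.

\begin{lem}\label{lem:min}
Let $\omega\ne0$ be closed. Let $g^a$ be minimal, for divisibility by the $x_r$, among the monomials that occur for some basis. Put $c_l=a_l-a_{l+1}$ for $1\le l\le d$. Then at most one $c_r$ is negative. In that case $c_r>-p$, we have $c_l\equiv0\bmod p$ for $l\ne r,r+1$, and $c_{r+1}\equiv-c_r\bmod p$ if $r<d$.
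\end{lem}

\begin{proof}
Take $p\mid\kappa$ and suppose $c_r<0$. If $s$ is the exponent of $z_{r+1}$ in $g^a$, that of $z_r$ is $ps+c_r$. In $\eta$, take the coefficient of the part of $g^a$ that involves the other variables. This is a form whose coefficients are rational functions of $z_r,z_{r+1}$, homogeneous of degree $(p+1)s+c_r$, with poles only at the rational points of $\PP^1$. By minimality its order is at least $s$ at each of these $p+1$ points.

For reasons of degree, the coefficients of $\dlog z_l$ for $l\ne r,r+1$ vanish, and so does the sum of the two other coefficients. So the form is a multiple of $(z_rdz_{r+1}-z_{r+1}dz_r)/(z_r^pz_{r+1}-z_rz_{r+1}^p)$. The multiplier has degree $(p+1)s+c_r+p-1$ and order at least $s$ at each rational point, whence $c_r>-p$. We also see that $\eta_a$ is a multiple of $\dlog x_r$, which determines $r$. As $\eta$ is closed, $\dlog g^a$ is a multiple of $\dlog x_r$ too. Its coefficient on $\dlog z_l$ is $c_l\bmod p$, and this gives the congruences.
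\end{proof}

\begin{coro}\label{cor:DL}
Let $\omega\neq0$ be a closed eigenform on $Y$.
\begin{enumerate}
\item If $\omega$ is logarithmic with nontrivial character, this character is some $\chi_{b,i}$ of type $n$.
\item If $\omega$ has weight $(b,j)$, one of its leading coefficients is nonzero.
\end{enumerate}
\end{coro}

\begin{proof}
Let $g^a$ be as in the lemma.

1. By \eqref{eq:ord}, the conditions $\ord_d\ge0$ and $\ord_1\ge0$ read $\sum c_l[l]\le0$ and $\sum c_l([d]-[l-1])\le0$. The $c_l$ are not all zero, so one of them, say $c_r=-b$, is negative. If $r<d$ then $c_{r+1}\ge b$, which contradicts the first inequality. So $r=d$, and the other $c_l$ are nonnegative multiples of $p$. They vanish by the second inequality. Thus $g^a=g_n^b$.

2. Write $g^a=g_j^b\prod x_r^{n_r}$ and put $n_0=n_n=0$. Then
\[
c_l=b(\delta_{l,j}-\delta_{l+1,j})+p(n_{l+1}-n_l)-(n_l-n_{l-1}).
\]
Suppose $\max n_l>0$. At the last index $l$ where the maximum is attained, $c_l\le b\delta_{l,j}-p$. So $l=j$ and $c_j<0$. If the first such index were smaller than $j$, it would give a second negative $c_l$. So the maximum is attained only at $j$. Next, $c_j>-p$ gives $n_{j+1}=n_j-1$, and $c_l\ge0$ for $l>j$ gives $n_{j+1}\le\dots\le n_n=0$. Hence $g^a=g_j^bx_j$. If $j>1$ then $c_{j-1}=p-b$. If $j=1$ then $(c_1,c_2)=(b-p-1,1)$. Both contradict the congruences, so $g^a=g_j^b$.
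\end{proof}

\subsection{A vanishing theorem}

\begin{theo}\label{th:van}
Fix $\chi=\chi_{b,i}$. For every vertex $\Lambda$, let $\omega_\Lambda$ be a closed form on $Y_\Lambda$ of weight $(b,j)$, where $j$ is the type of $\chi$ at $\Lambda$. Suppose that the leading coefficient $m(e)$, as a function on frames, is invariant under rotation. Then all the $\omega_\Lambda$ vanish.
\end{theo}

\begin{proof}
By Corollary \ref{cor:DL} it suffices to show $m=0$.

\emph{Step 1. If $\chi$ has type $1$ at $\Lambda$, there is a homogeneous polynomial $P_\Lambda$ of degree $b$ on $V_\Lambda$ such that $m(e)=P_\Lambda(e_1)$ for all frames spanning $\Lambda$.}

Take $\kappa=b$ and write $\eta=z_1^b\sum\varphi_r\dlog x_r$ with $\varphi_r\in k[[x]]$. Since $\ord_r(g_1)\equiv-1\bmod p$, we have $\varphi_r(0)=-b\,m(e)$. The residue $z_1^b\varphi_r|_{x_r=0}$ depends only on $U=\langle e_1,\dots,e_r\rangle$. It is a rational function on $(U\otimes k)\times\PP(V_\Lambda/U)$, homogeneous of degree $b$. The weight condition shows that it has no pole along any rational hyperplane of either factor. So it is a polynomial on $U$, and its value at $e_1$ is $-b\,m(e)$.

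Taking $r=1$, we see that $m(e)$ is a function $P_\Lambda(e_1)$ of $e_1\in V_\Lambda$; put $P_\Lambda(0)=0$. Taking $r=2$, we see that $P_\Lambda$ is a homogeneous polynomial of degree $b$ on every plane. So if $\nabla_u$ is the difference operator in the direction $u$, then $\nabla_u^bP_\Lambda$ is the constant $b!\,P_\Lambda(u)$. As $b<p$, the $\nabla_u^b$ generate the $b$-th power of the augmentation ideal $I$ of the group algebra of $V_\Lambda$. Hence $I^{b+1}P_\Lambda=0$, and $P_\Lambda$ is a polynomial of degree at most $b$. It is homogeneous because it is so on every line.

\smallskip
Now fix a lattice $M$ at which $\chi$ has type $n$. For a nonzero form $\lambda:M\to\F_p$, the type at $\Lambda_\lambda=p^{-1}\ker\lambda$ is $1$. Choose $u\in M$ with $\lambda(u)=1$. For $y\in\ker\lambda$ put
\[
Q(\lambda)=P_{\Lambda_\lambda}(u),\qquad\Phi(y,\lambda)=(\partial_{y/p}P_{\Lambda_\lambda})(u),
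\]
where $\partial$ is the directional derivative. Then $\Phi$ is additive in $y$, and Euler's identity gives
\begin{equation}\label{eq:euler}
\Phi(pw,\lambda)=b\,\lambda(w)\,Q(\lambda)\qquad(w\in M).
\end{equation}
Every value of $m$ is some $Q(\lambda)$, for some $M$.

\smallskip
\emph{Step 2. Let $y\in M\setminus pM$, and let $\Pi$ be a plane of forms vanishing on $y$. Then $\Phi(y,\cdot)$ is a homogeneous polynomial of degree $p-b$ on $\Pi\setminus0$.}

The type at $\Lambda=M+\Z_p\,y/p$ is $n-1$. Choose a frame $(w_1,\dots,w_{n-3},f_1,f_2,f_3)$ of $\Lambda$ with $f_3=y/p$, with the other vectors in $M$, and with the $w_l$ killed by $\Pi$. Call the last three coordinates $t_1,t_2,t_3$. Then $g_{n-1}=g'\,t_1^{p-1}t_2$, where $g'$ is a monomial in the other coordinates. Expand $\omega_\Lambda$ with $\kappa=bp^{n-2}$, take the coefficient of $g'^{\,b}$, and drop the differentials of the other coordinates. We get a closed form $\eta'=\sum\psi_l\dlog t_l$, rational in $t$ and homogeneous of degree $bp$, with poles only on rational lines. For every basis of $\langle f_1,f_2,f_3\rangle$, its coefficients lie in $(t_1^{p-1}t_2)^b\,k[[t_2/t_1,t_3/t_2]]$.

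The part of $\eta'$ of degree $b(p-1)$ in $t_1$ is closed, and $p\nmid b(p-1)$. So it equals $d\big(t_1^{b(p-1)}P(t_2,t_3)\big)$, where $P$ is homogeneous of degree $b$ and has no poles. Let $\lambda\in\Pi$ be the form $t_2$. By invariance under rotation, $P$ and $P_{\Lambda_\lambda}$ agree at the rational points of $\langle f_2,f_3\rangle$, hence as polynomials on this plane. In particular the coefficient of $t_2^{b-1}t_3$ in $P$ is $\Phi(y,\lambda)$.

Let $\psi(t_1,t_2)$ be the coefficient of $t_3$ in $\psi_3$. It has degree $bp-1$ and does not depend on the basis of $\langle f_1,f_2\rangle$. For each such basis,
\[
\psi=\Phi(y,\lambda)\,t_1^{b(p-1)}t_2^{b-1}+O(t_2^b).
\]
Hence $\psi=(t_1^pt_2-t_1t_2^p)^{b-1}R$ with $R$ a polynomial of degree $p-b$. For the bases of determinant $1$ we get $\Phi(y,\lambda)=R(f_1)$, and $\lambda=\det(f_1,\cdot)$ is linear in $f_1$. This proves Step 2.

\smallskip
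\emph{Step 3. We have $Q=0$.}

Choose a basis of $M$, and consider only the vectors $y$ and forms $\lambda$ supported on the first three coordinates. The functions $F(y,\lambda)=\lambda_1^{b-1}\Phi(y,\lambda)$ and $q(\lambda)=b\lambda_1^bQ(\lambda)$ depend only on the point $\lambda\in\PP^2(\F_p)$. A homogeneous polynomial of degree $p-1$ has sum zero over $\PP^1(\F_p)$. So Step 2 gives
\begin{equation}\label{eq:line}
\sum_{\lambda\in\PP^2(\F_p),\ \lambda(y)=0}F(y,\lambda)=0 .
\end{equation}
Comparing $y$ with $y+(p,0,0)$ and using \eqref{eq:euler}, we see that $q$ has sum zero over every line.

Let $p$ be odd. Add the relations \eqref{eq:line} for $y=(1,s,t)$, where $s,t$ are integers in $(-p/2,p/2)$. If $\lambda_2\lambda_3\ne0$, the $y$ killed by $\lambda$ add up to $(p,0,0)$, so $\lambda$ contributes $q(\lambda)$. Otherwise they add up to a vector $pw$ with $\lambda(w)=0$, and $\lambda$ contributes nothing. Thus $\sum_{\lambda_2\lambda_3\ne0}q(\lambda)=0$. The range of summation consists of $p-1$ lines through $(1,0,0)$ with this point removed, so the sum equals $q(1,0,0)$. Hence $Q(1,0,0)=0$.

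If $p=2$, add the relations \eqref{eq:line} for the seven nonzero $y\in\{0,1\}^3$. The three vectors killed by $\lambda$ add up to some $2w$, and $\lambda(w)\ne0$ only for $\lambda=(1,1,1)$. Hence $Q(1,1,1)=0$.

In both cases the basis was arbitrary, so $Q=0$.
\end{proof}

\subsection{A maximum principle}

\begin{coro}\label{cor:max}
Fix $\chi=\chi_{b,i}$. Suppose given closed $1$-forms with character $\chi$, namely $\omega_s$ on $\Sigma_s$ for each vertex and $\omega_\sigma$ over $B_\sigma$ for each chamber. If $M=\sup_s\|\omega_s\|_s$ is finite, and $\|\omega_s-\omega_\sigma\|_s\le M'$ whenever $s\in\sigma$, then $M\le M'$.
\end{coro}

\begin{proof}
Suppose $M>M'$. After scaling, there is $\epsilon\in\OO_C$ with $\max(M',|p|)\le|\epsilon|<M\le1$. Then $\|\omega_\sigma\|_s\le1$ for all $s\in\sigma$. Monomial by monomial, this says that the coefficients of $\omega_\sigma$ lie in $g_j^b\,\OO_L[[x_1,\dots,x_n]]/(x_1\cdots x_n-p)$. So $\theta^{bp^{j-1}}\omega_s$ reduces modulo $\epsilon$ to a closed form of weight $(b,j)$ on $Y_s$, with coefficients in $\OO_C/\epsilon$. Its leading coefficient is the constant term of $\omega_\sigma$, hence is invariant under rotation. Apply a $k$-linear form $\OO_C/\epsilon\to k$ that does not kill all these reductions. The result contradicts Theorem \ref{th:van}.
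\end{proof}

\section{Conductors}\label{sec:cond}

\subsection{General facts on $\F_p$-torsors}

Let $\phi(X)=1+X+\cdots$ be the isomorphism over $\Z_p$ from the Lubin--Tate group of $pX+X^p$ to the multiplicative group. For $|f|<|\varpi|^{-p}$, the Kummer torsor of $\phi(\varpi^pf)$ has the equation $y^p-y=f$. We write $\as f$ for its class, and identify $\mu_p$ with $\F_p$ accordingly. The class $\as f$ is zero if $f$ is small. The group law is additive up to terms of degree $\ge p$, so $\as f$ is additive in $f$ for $|f|<|p|^{-1}$.

Let $\KK_s$ be the completed fraction field of $\OO(\Sigma_s)$ over $L$. It embeds in the completion $\KK_{\sigma,s}$ of the fraction field of $B_\sigma$ for $|\cdot|_s$. The two residue fields have the same $p$-basis $x_1,\dots,x_d$.

Let $c\in H^1(\Sigma,\F_p)$. By Epp's theorem \cite{E}, for $L$ large the corresponding extension of $\KK_s$ has ramification index $1$. The \emph{conductor} $\rho_s$ is the smallest $\rho\in[1,|\varpi|^{-p}]$ such that $c$ is the Kummer class over $\KK_s$ of a unit $u$ with $|u-1|\le|\varpi|^p\rho$. If $\rho_s>1$, the leading term of an optimal $u$ is not a $p$-th power, so $|\dlog u|=|\varpi|^p\rho_s$.

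If two units $u,u'$ have the same class and satisfy the bound for $\rho$, then $u/u'=w^p$ with $|w-1|\le|\varpi|\rho^{1/p}$. Therefore
\begin{equation}\label{eq:amb}
|\dlog u-\dlog u'|\le|\varpi|^p\rho^{1/p}.
\end{equation}
In particular the conductor does not change if we enlarge $L$ or pass to $\KK_{\sigma,s}$.

\subsection{Technical lemmas}

For the rest of this section, $c$ lies in an isotypic component of the $\F_p[T]$-module $H^1(\Sigma,\F_p)$ other than the invariants. This component corresponds to an orbit $O$ of nontrivial characters under $\chi\mapsto\chi^p$, and to an idempotent $e_O\in\Z_p[T]$.

\begin{lem}\label{lem:rep}
We have $\rho_s<|\varpi|^{-p}$ for all $s$. Moreover $c=\as{f_s}$ on $\Sigma_s$ and $c=\as{f_\sigma}$ over $B_\sigma$, with $|f_s|\le\rho_s$ and $|f_\sigma|\le\max_{s\in\sigma}\rho_s$.
\end{lem}

\begin{proof}
Locally on the smooth model of $\Sigma_s$, the class $c$ is that of a unit $u$. The class group of the log regular local ring $R_\sigma$ is that of its monoid \cite{Is}. So over $B_\sigma$ the class $c$ is that of a monomial times a unit of $R_\sigma$. It follows that the forms $\dlog\bar u$ glue to a closed logarithmic form on $Y_s$, with characters in $O$, which is fixed by the Cartier operator. If its $\chi$-component is nonzero, so is its $\chi^p$-component. But $\chi$ and $\chi^p$ cannot both have type $n$. By Corollary \ref{cor:DL} the form vanishes.

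So the $\bar u$ are $p$-th powers, and $\rho_s<|\varpi|^{-p}$. Their $p$-th roots trivialize the reduction of the line bundle attached to $c$, so $c$ is the class of a global unit of $\OO^+(\Sigma_s)$. On a chamber the monomial must be a $p$-th power, so $c$ is the class of a unit of $R_\sigma$.

Let $R$ be $\OO^+(\Sigma_s)$ or $R_\sigma$, and let $\pi_L$ be a uniformizer of $L$. An element of $R/\pi_L$ that is a $p$-th power at each generic point is a $p$-th power. This holds by normality in the first case, and by inspection of the monomials in the second. Suppose that $c$ is the class of $1+\pi_L^mg$, with $\bar g\neq0$ and $|\pi_L^m|>|\varpi|^p\rho_s$ at all the relevant vertices. By definition of the conductor, $p\mid m$ and $\bar g$ is a $p$-th power at each generic point. So $\bar g=\bar g_1^p$, and dividing by $(1+\pi_L^{m/p}g_1)^p$ increases $m$. We reach the required bound after finitely many steps.
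\end{proof}

\begin{lem}\label{lem:unr}
If $\rho_s=1$ for all $s$, then $c=0$.
\end{lem}

\begin{proof}
Since $R_\sigma$ is strictly henselian, $\as{f_\sigma}=0$. So the covering $y^p-y=\bar f_s$ of $Y_s$ is unramified at all the valuations $\ord_U$. Project $Y_s$ to $\PP(V_s/\F_pe_1)$. The generic fibre has an equation $w^{[n]}=a(t)$, where $w=1/z_2$, $t=z_1/z_2$, and $a$ is a separable additive polynomial. It is a Galois covering of the $w$-line by a $p$-group, totally ramified at infinity and \'etale elsewhere. By the Deuring--Shafarevich formula its smooth completion has $p$-rank zero. Our covering is unramified on this complete curve, so it comes from the function field of the base. Its class is then $T$-invariant, hence zero. We conclude by Lemma \ref{lem:glue}.
\end{proof}

\subsection{The bound}

\begin{prop}\label{prop:bound}
If $c\ne0$, then $O=\{\chi_{b,i}\}_i$ for some $b$. The functions $f_s,f_\sigma$ can be chosen with characters in $O$ and with
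\[
\|f_s\|_s\le1,\qquad\|f_\sigma\|_s\le1\qquad(s\in\sigma).
\]
We can also require that the terms of $f_\sigma$ with exponent divisible by $p$ have norm $<|\theta|^{-1}$.
\end{prop}

\begin{proof}
Let $\rho=\sup\rho_s$, which is $>1$ by Lemma \ref{lem:unr}. Put $\omega_s=\varpi^{-p}\dlog\phi(\varpi^pf_s)$, and define $\omega_\sigma$ likewise. These forms are closed, have norm $\le\rho$, and satisfy $\sup|\omega_s|=\rho$. By \eqref{eq:amb}, both $\omega_s-\omega_\sigma$ and $\omega_s-e_O\omega_s$ have norm $\le\rho^{1/p}$ at $s$.

\emph{The orbit.} Choose $s$ and $\chi\in O$ such that the $\chi$-component of $\omega_s$ has norm $>\max(\rho^{1/p},\rho|\theta|)$. Its leading term is a nonzero closed form on $Y_s$, whose monomials occur in the $\omega_\sigma$ with the same norm. A monomial with $\ord_r<0$ would have norm $>\rho$ at a neighbouring vertex. So this form is logarithmic, and $\chi$ is some $\chi_{b,i}$ by Corollary \ref{cor:DL}.

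\emph{A first bound.} Apply Corollary \ref{cor:max} to each $\chi\in O$, with $M'=\rho^{1/p}|\theta|^b$. We get $\rho\le\rho^{1/p}|\theta|^{b-bp^{d}}$. Hence $\rho\le|p|^{-(p^n-p)/N}<|p|^{-1}$.

\emph{The sharp bound.} We are now in the range where $\as f$ is additive. So we may apply $e_O$ to the functions, and replace a summand $g^p$ by $g$ modulo small elements.

At a vertex, choose a $T$-stable complement of the $p$-th powers in $e_O\OO(Y_s)$. We can reduce $f_s$ to a combination of lifts of elements of this complement. Then each component of $f_s$ that is not small has the same norm as its differential.

On a chamber, the sum of the terms of $f_\sigma$ with exponent divisible by $p$ is a $p$-th power modulo small elements, after enlarging $L$. Replace it by its $p$-th root. After finitely many such steps these terms have norm $<|\theta|^{-1}$, and so have weighted norm $<1$. Every other term has the same norm as its differential.

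Let $M$ be the supremum of all the $\|f_s\|_s$ and $\|f_\sigma\|_s$, and suppose $M>1$. Then $M$ is also the supremum of the $\|df_s\|_s$ and $\|df_\sigma\|_s$. In $\KK_{\sigma,s}$ we have $f_s-f_\sigma\equiv g^p-g$ modulo small elements, with $g=e_Og$. If $\|g\|_s>1$, then $\|g\|_s^p\le\|g^p\|_s=\|f_s-f_\sigma\|_s$. So $\|g\|_s\le M^{1/p}$ in all cases. As $d(g^p)$ is small, we obtain $\|df_s-df_\sigma\|_s\le M^{1/p}$. Hence $M=\sup\|df_s\|_s$, and Corollary \ref{cor:max} gives $M\le M^{1/p}$. This is a contradiction.
\end{proof}

\section{The torsor attached to a measure}\label{sec:exist}

Let $\sigma$ be a chamber. A \emph{system} on $\sigma$ is a family of functions $\nu_\Lambda:V_\Lambda\to\Of$, indexed by the lattices of $\sigma$ and invariant under homothety by $p$, such that
\begin{equation}\label{eq:sys}
\nu_\Lambda(u)=\Big(\sum_{v\in V_{\Lambda'},\ v\mapsto u}\nu_{\Lambda'}(v)\Big)^{[\Lambda:\Lambda']}\qquad(p\Lambda\subsetneq\Lambda'\subsetneq\Lambda,\ u\in\Lambda'/p\Lambda).
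\end{equation}
A measure $\mu\in\MM$ gives the system $\nu_\Lambda(v)=\mu(v+p\Lambda)^{\vol\Lambda}$. A system defines on each $\Sigma_\Lambda$ the class
\[
c_\Lambda(\nu)=\Big\langle\sum_{v\ne0}\big(\nu_\Lambda(v)-\nu_\Lambda(0)\big)\sum_{b=1}^{p-1}h_v(z^\Lambda)^b\Big\rangle .
\]
This is well defined and additive in $\nu$, because $|h_v(z^\Lambda)^b|<|p|^{-1}$. By Lemma \ref{lem:glue}, the next statement gives the existence and uniqueness of $c(\mu)$.

\begin{prop}\label{prop:exist}
For every system $\nu$, the classes $c_\Lambda(\nu)$ extend to a class on $\Sigma_\sigma$.
\end{prop}

\begin{proof}
Fix a frame $e$ of $\sigma$ and $a\in\Of$. At the vertex where $e_n$ occupies position $j$ in the rotated frame, put
\[
\nu=a^{p^{n-j}}\mathbf 1_{A_j}\quad(j<n),\qquad\nu=a\mathbf 1_{A_n}+a^{p^n}\quad(j=n).
\]
We check \eqref{eq:sys} for a vertex $\Lambda$ with position $j$ and for $\Lambda'=\Lambda_r$. Put $U=\Lambda'/p\Lambda$. If $j\le r$, the subspace $A_{j+n-r}\subset V_{\Lambda'}$ maps bijectively onto $A_j\cap U$, and a constant has sum zero over each fibre. If $j>r$, then $A_j\cap U=\emptyset$, and $A_{j-r}\subset V_{\Lambda'}$ maps onto $U$ with fibres of cardinality $p^{n-j}$. The relation follows in both cases. By Lemmas \ref{lem:h} and \ref{lem:gamma}, the classes of this \emph{elementary system} are the restrictions of $\as{a\sum_b\gamma_n^b}$.

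Call a vector at a vertex of $\sigma$ \emph{generic} if its last coordinate in the rotated frame is nonzero. Let $I$ be the finite set of generic vectors at all the vertices. For each $\iota\in I$ choose a frame of $\sigma$ ending with $\iota$, and add up the elementary systems with parameters $a_\iota$. The value of the sum at $\iota$ is $a_\iota$ plus an $\F_p$-linear combination of powers $a_{\iota'}^{p^m}$ with $m\ge1$. This defines an \'etale endomorphism of $\mathbb G_a^I$. It is surjective on $k$-points, hence on $\Of$-points. So we may assume that $\nu$ vanishes on generic vectors.

A nonzero $u\in V_\Lambda$ whose last nonzero coordinate has index $r<n$ has only generic preimages in $V_{\Lambda_r}$. So \eqref{eq:sys} gives $\nu_\Lambda=m_\Lambda\mathbf 1_{\{0\}}$, with $m_\Lambda=m_{\Lambda'}^{[\Lambda:\Lambda']}$ and hence $m_\Lambda^{p^n}=m_\Lambda$. The union of the $A_j$ meets every line of $V_\Lambda$ once. Therefore the $c_\Lambda(\nu)$ are the restrictions of $\big\langle\sum_jm_\Lambda^{p^{j-n}}\gamma_j^{p-1}\big\rangle$.
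\end{proof}

Let $\MM_b\subset\MM$ be the subgroup where $\mu(tA)=t^b\mu(A)$ for $t\in\Z_p^\times$. Then $\MM=\bigoplus_{b=1}^{p-1}\MM_b$. Let $\mathcal H_b$ be the component of $H^1(\Sigma,\F_p)$ for the orbit $\{\chi_{b,i}\}_i$. Since $h_{tv}=t^{-1}h_v$, only the exponent $b$ contributes to $c_\Lambda$ when $\mu\in\MM_b$. So $c(\MM_b)\subset\mathcal H_b$.

\section{Classification of the torsors}\label{sec:end}

By Proposition \ref{prop:bound}, $H^1(\Sigma,\F_p)=H^1(\HH,\F_p)\oplus\bigoplus_b\mathcal H_b$. It remains to show that $\MM_b\to\mathcal H_b$ is bijective. We fix $b$ and put $\ag=\{x\in\Of:|x|\le|\theta|^{bp^d}\}$.

\subsection{Technical lemmas}

\begin{lem}\label{lem:const}
A function $f\in\OO(Y_\Lambda)$ with $\ord_\ell f\ge0$ for all lines $\ell\subset V_\Lambda$ is constant.
\end{lem}

\begin{proof}
We may assume that $f$ is a nonzero eigenfunction. Then $f^{[n]}=P/\Delta^m$, where $P$ has degree $m[n]$ and multiplicity $\ge m[n-1]$ at each rational point. So it suffices to prove the following for all $n\ge2$. If a homogeneous $P\neq0$ has multiplicity $\ge t$ at each rational point and $[n-1]\deg P\le[n]t$, then equality holds and $P$ is a constant times a power of $\Delta$.

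This is clear if $t=0$. If $t>0$, then $P$ vanishes on every rational hyperplane. This is obvious for $n=2$, and follows by induction for $n>2$ because $[n]/[n-1]<[n-1]/[n-2]$. We conclude by induction on the degree, replacing $(P,t)$ by $(P/\Delta,t-[n-1])$.
\end{proof}

\begin{lem}\label{lem:meas}
Let $X$ be an $\F_p$-vector space and $\varepsilon>0$. For each lattice of volume $\le\varepsilon$, let $\beta_\Lambda:V_\Lambda\to X$ be a function. Suppose that, with the notation of \eqref{eq:sys},
\[
\beta_\Lambda(u)=\sum_{v\mapsto u}\beta_{\Lambda'}(v)-\sum_{v\mapsto0}\beta_{\Lambda'}(v).
\]
Then there is a unique measure $\mu:\SC\to X$ with $\beta_\Lambda(v)=\mu(v+p\Lambda)-\mu(p\Lambda)$.
\end{lem}

\begin{proof}
Summing over $v$ forces $\mu(\Lambda)=\sum\beta_\Lambda$. So we must put $\mu(v+p\Lambda)=\beta_\Lambda(v)+\sum\beta_{p\Lambda}$ for $v\in\Lambda$. Summing the hypothesis for the pair $(\Lambda',p\Lambda)$ gives $\sum_{v\mapsto0}\beta_{\Lambda'}(v)=\sum\beta_{p\Lambda}$. It follows that
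\[
\mu(u+p\Lambda)=\sum_{v\mapsto u}\mu(v+p\Lambda').
\]
For a lattice $M$, call the sets $v+p(\Z_pv+M)$ the \emph{$M$-atoms}. They partition $E$. If $M\subset\Lambda$ and $u\in\Lambda$, then $\mu(u+p\Lambda)$ is the sum of the values of $\mu$ on the $M$-atoms in $u+p\Lambda$. Indeed, either $\Lambda=\Z_pu+M$, or we apply the last formula to a sublattice $\Lambda'$ of index $p$ containing $\Z_pu+M$ and use induction on $[\Lambda:M]$. For $i$ large, a given element of $\SC$ is a finite combination of $p^i\Z_p^n$-atoms on which $\mu$ is defined. We have just seen that the resulting value does not depend on $i$.
\end{proof}

\subsection{Restriction to a vertex}

\begin{prop}\label{prop:vertex}
Let $c\in\mathcal H_b$. For every $\Lambda$ there is a unique function $\alpha_\Lambda:V_\Lambda\to\Of/\ag$, homogeneous of degree $b$ and vanishing at $0$, such that
\[
c-\Big\langle\sum_{v\neq0}\alpha_\Lambda(v)\,h_v(z^\Lambda)^b\Big\rangle
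\]
has conductor $1$ at $\Lambda$. Let $e$ be a frame of $\Lambda$, let $f_\sigma$ be as in Proposition \ref{prop:bound}, and let $a$ be the coefficient of $g_1^b$ in $f_\sigma$. Then $\alpha_\Lambda(e_1)=-a^{p^d}$.
\end{prop}

\begin{proof}
Put $Y=Y_\Lambda$, $V=V_\Lambda$ and $\mathcal Q=C^\flat/\Of$. Functions of norm $<|p|^{-1}$, taken modulo those of norm $\le1$, embed in $\OO(Y)\otimes_k\mathcal Q$. The $p$-th power becomes the Frobenius $F$.

\emph{Polar parts.} Let $\ell=\F_pe_1$, and let $\mathsf k$ be the function field of $\PP(V/\ell)$. By \eqref{eq:ord}, the completion of $k(Y)$ at $\ord_\ell$ is $\mathsf k((t))$ with $t=H_2$. Put $\mathcal P_\ell=\mathsf k((t))/\mathsf k[[t]]$. Choose a $k$-linear complement $\mathsf k'$ of $\mathsf k^p$ in $\mathsf k$, compatible with the subring of functions that are regular outside the rational hyperplanes. Modulo $F-1$, an element of $\mathcal P_\ell\otimes\mathcal Q$ has a unique \emph{normal form} $\sum_{m>0}a_mt^{-m}$, with $a_m\in\mathsf k'\otimes\mathcal Q$ for $p\mid m$.

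The same holds over the fraction field $\hat{\mathsf k}$ of $k[[x_2,\dots,x_d]]$. Since $\hat{\mathsf k}^p\cap\mathsf k=\mathsf k^p$, we can use a complement containing $\mathsf k'$. Then $f_\Lambda$ and $f_\sigma$ have the same normal form.

By Proposition \ref{prop:bound}, the image of $f_\sigma$ lies in $\sum_jg_j^b\,k[[x_1,\dots,x_d]]\otimes\Of$. By \eqref{eq:ord}, $\ord_1$ is positive on $g_j^b$ for $j\ge2$ and on $g_1^bx_1$. So the polar part of $f_\sigma$ is $\varphi z_1^b$, where $\varphi$ is a power series in $x_2,\dots,x_d$ with constant term $a$. This is a single term, and its order $m=b[d]$ is prime to $p$. So it is the normal form of $f_\Lambda$.

Consequently $\varphi$ is a function on $\PP(V/\ell)$, regular outside the rational hyperplanes, which depends only on $e_1$. By varying the rest of the frame, we see that it has no poles. So $\varphi$ is the constant $a$. This constant is well defined modulo elements of norm $\le|\theta|^b$. We put $\alpha_\Lambda(e_1)=-a^{p^d}\in\Of/\ag$.

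For $v\notin\ell$ the function $h_v$ vanishes along $\ord_\ell$. So Lemma \ref{lem:h} for $A=\{z_1=1\}$ shows that $h_{e_1}^b$ and $z_1^{bp^d}$ have the same polar part. Hence, for any homogeneous $\alpha$, the normal form of $\sum_v\alpha(v)h_v^b$ at $\ell$ is $-\alpha(e_1)^{p^{-d}}z_1^b$. This proves uniqueness. It also shows that the polar parts of $f=f_\Lambda-\sum_v\alpha_\Lambda(v)h_v^b$ form an element $(F-1)g$, with $g\in\bigoplus_\ell\mathcal P_\ell\otimes\mathcal Q$.

\emph{Globalization.} Let $X$ be the cokernel of $\OO(Y)\to\bigoplus_\ell\mathcal P_\ell$. The image $\xi$ of $g$ in $X\otimes\mathcal Q$ is fixed by $F$. Let $X_0$ be the smallest subspace with $\xi\in X_0\otimes\mathcal Q$. It is finite-dimensional and $X_0\subset F(X_0)$, so $F$ is bijective on $X_0$. Thus $X_0$ has a basis of fixed vectors. As $F$ has no nonzero fixed point in $\mathcal Q$, we get $\xi=0$. So $g$ comes from $\OO(Y)\otimes\mathcal Q$, and $f-(F-1)g$ is constant by Lemma \ref{lem:const}. Hence $\as f$ has conductor $1$.
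\end{proof}

\subsection{End of the proof of Theorem \ref{thA}}

Let $c\in\mathcal H_b$ and $p\Lambda\subsetneq\Lambda'\subsetneq\Lambda$. We claim that, in $\Of/\ag$,
\begin{equation}\label{eq:edge}
\alpha_\Lambda(u)=\Big(\sum_{v\mapsto u}\alpha_{\Lambda'}(v)-\sum_{v\mapsto0}\alpha_{\Lambda'}(v)\Big)^{[\Lambda:\Lambda']}\qquad(u\in\Lambda'/p\Lambda).
\end{equation}
This holds for the classes $c(\mu)$, by \eqref{eq:sys}. Moreover, every homogeneous function $\alpha:V_{\Lambda'}\to\Of$ with $\alpha(0)=0$ comes from some $\mu\in\MM_b$. To see this, put $S=\sum\alpha$ and place the mass $\alpha(v)+S^{p^n}$ at a lift of each $v\neq0$, equivariantly for $\F_p^\times$. Then extend by $\mu(pA)=\mu(A)^{p^n}$ and $\mu(\Lambda')=S$.

So to prove \eqref{eq:edge} we may assume $\alpha_{\Lambda'}=0$, that is, $\rho_{\Lambda'}=1$. For $u\neq0$, choose a frame of $\Lambda$ with $e_1=u$ and $\Lambda_r=\Lambda'$. Then $|f_\sigma|_{\Lambda'}<|\theta|^{-1}$, since otherwise the leading term of $f_\sigma$ at $\Lambda'$ would not be a $p$-th power. Since $\ord_r(g_1^b)\le-1/N$, it follows that $|ag_1^b|_\Lambda<1$. Thus $\alpha_\Lambda(u)=0$, which proves \eqref{eq:edge}.

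For $\varepsilon\in p^\Z$, apply Lemma \ref{lem:meas} to the functions $\alpha_\Lambda^{1/\vol\Lambda}$, with values in $\Of/\ag^{1/\varepsilon}$. By uniqueness, the resulting measures are compatible as $\varepsilon\to0$, and their limit $\mu$ belongs to $\MM_b$. Taking $\varepsilon=\vol\Lambda$, we see that $c$ and $c(\mu)$ have the same $\alpha_\Lambda$. So $c=c(\mu)$ by Lemma \ref{lem:unr}. If $c(\mu)=0$, the same uniqueness shows that $\mu$ vanishes modulo every $\ag^{1/\varepsilon}$. Hence $\MM_b\cong\mathcal H_b$.

Finally, $\OO^*(\HH)$ has index $[n]$ in $\OO^*(\Sigma)$ \cite[Th.~5.1]{J}. So $\OO^*(\Sigma)/p=H^1(\HH,\F_p)$, and the Kummer sequence gives $\Pic(\Sigma)[p]\cong\MM$.\qed

\section{Application to Scholze's functor}

Let $\Sigma_\infty$ be the fibre of the determinant map, on the Drinfeld tower at infinite level over $C$, at a point whose fibre lies above $\Sigma$. It is a $J$-torsor over $\Sigma$. By the duality of Faltings and Fargues, in the form of \cite[Th.~7.2.3]{SW}, it is also a $G$-torsor over $\PP^d_C$. It is connected \cite{St}. The sheaf $\FF_\pi$ is obtained from the constant sheaf $\pi$ by descent along this torsor.\footnote{We normalize the action of $G$ so that $\Sigma_\infty\to\HH$ is equivariant. The other convention replaces $E$ by its dual.} So $H^0(\PP^d_C,\FF_\pi)=\pi^G$. Since $\PP^d_C$ is quasi-compact, $H^1(\PP^d_C,\FF_\pi)$ is a smooth representation of $\SL_1(D)$.

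As in \cite[\S3]{CDN2}, we compare the two presentations of the stack $[\PP^d_C/J]=[\Sigma/G]$. If $\pi^G=0$, the two descent spectral sequences give a $T$-equivariant exact sequence
\begin{equation}\label{eq:HS}
0\to H^1(G,\pi)\to H^1(\PP^d_C,\FF_\pi)^J\to H^1(\Sigma,\pi)^G\to H^2(G,\pi),
\end{equation}
where $T$ acts trivially on the groups $H^i(G,\pi)$.

\begin{lem}\label{lem:pi}
There is an injection
\[
H^1(\Sigma,\pi)^G\hookrightarrow\Hom_G(\St_1,\pi)\oplus\varprojlim_m\Hom_G\big(\SC,\ \Of/(p^\flat)^m\otimes\pi\big).
\]
It sends the $T$-invariants to the first summand and their $T$-stable complement to the second.
\end{lem}

\begin{proof}
Applying a linear form on $\pi$ to a class gives, by Theorem \ref{thA}, an element of $\St_1^\vee\oplus\MM$. Its value on a given test function, modulo $(p^\flat)^m$, depends only on the restriction of the class to a fixed quasi-compact open subset. This follows from \cite[Th.~4.5]{J} for the first summand, and from Section \ref{sec:end} for the second. On such a subset the class has coefficients in a finite-dimensional subspace of $\pi$. So these values define elements of $\pi$ and of $\Of/(p^\flat)^m\otimes\pi$. Injectivity follows from Lemma \ref{lem:glue}.
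\end{proof}

\begin{lem}\label{lem:fin}
If $\pi$ is admissible over a field of characteristic $p$, then $\Hom_G(\SC_0,\pi)$ and $\Hom_G(\SC,\pi)$ are finite-dimensional.
\end{lem}

\begin{proof}
The module $\SC_0$ is the increasing union of the submodules spanned by the $\mathbf 1_{v+p\Lambda}$ with $v\in\Lambda\setminus p\Lambda$ and $\vol\Lambda=p^{-i}$. Each of these is generated by one such function, and the stabilizers fall into $n$ conjugacy classes of open subgroups. So $\Hom_G(\SC_0,\pi)$ is an inverse limit of spaces of bounded dimension. For the second assertion, note that $\SC/\SC_0=\F_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
1. Let $0\to\pi\to\tilde\pi\to H^1(G,\pi)\to0$ be the universal extension of a trivial representation by $\pi$. Then $\tilde\pi^G=0$, and $H^1(G,\tilde\pi)=0$ because $G$ is perfect. We obtain an exact sequence
\[
0\to H^1(G,\pi)\to H^1(\PP^d_C,\FF_\pi)\to H^1(\PP^d_C,\FF_{\tilde\pi}).
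\]
Neither $\SC_0$ nor $\St_1$ has a nonzero invariant linear form. Indeed, both are spanned by indicator functions of balls, and each ball is the disjoint union of $p^m$ translates of a smaller one, for some $m\ge1$. So a $G$-map from either of them to $\tilde\pi$ lands in $\pi$, and is zero. Then $\Hom_G(\SC,\tilde\pi)=0$ as well. By Lemma \ref{lem:pi} and \eqref{eq:HS}, $H^1(\PP^d_C,\FF_{\tilde\pi})^J=0$. Since $J$ is a pro-$p$ group, $H^1(\PP^d_C,\FF_{\tilde\pi})=0$.

2. By \eqref{eq:HS}, the quotient in question is the complement of the $T$-invariants in $H^1(\Sigma,\pi)^G$. Put $X=\Hom_G(\SC,\pi)$. By Lemmas \ref{lem:pi} and \ref{lem:fin}, this complement embeds in the group of $\mu\in\Of\otimes X$ on which the homothety $p$ of $E$ acts as $F^n\otimes1$. By Lang's theorem these $\mu$ lie in $k\otimes X$ and form an $\F_{p^n}$-vector space of dimension $\dim X$. On each chamber, the system of such a $\mu$ involves only a finite-dimensional subspace of $\pi$. So $\mu$ comes from a class in $H^1(\Sigma,\pi)^G$, by Proposition \ref{prop:exist} and Lemma \ref{lem:glue}.
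\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
As $\pi$ is not a character, $\pi^G=0$. The group $\GL_n(\Q_p)\times\Q_p^\times$ acts through an abelian quotient on the finite-dimensional space $\Hom_G(\SC_0,\pi)$. If this space is nonzero, it contains an eigenvector. Then a twist of $\pi$ is a quotient of the coinvariants of $\SC_0\otimes k$ for a character of $\Q_p^\times$. These coinvariants are induced from a character of the stabilizer of a line, so this case is excluded. Similarly $\Hom_G(\St_1,\pi)\ne0$ would make $\pi$ a twist of the irreducible representation $\St_1$. So Theorem \ref{thB} applies. Supersingular representations satisfy the hypothesis because they are supercuspidal \cite{H}.
\end{proof}

\end{document}
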